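# Generic rigidity below the Janet dimension, and Moore's conjecture on products

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a generic $n$-dimensional submanifold of $\mathbb R^N$ is determined up to congruence by its induced metric, on every connected open subset, whenever $N<n(n+1)/2$. The bound is optimal. We deduce that Moore's 1971 conjecture on isometric immersions of Riemannian products holds for generic factors in a quadratic range of codimensions. We then show that the conjecture is false in general: the least dimension of a Euclidean isometric immersion is not additive under products.

## 1. Introduction

Put $s_n=n(n+1)/2$. Maps are smooth unless stated otherwise. An immersion $f\colon M^n\to\mathbb R^N$ is **everywhere rigid** if, for every connected open $U\subset M$, every map $U\to\mathbb R^N$ inducing the same metric as $f$ is congruent to $f|_U$. The second map is not assumed to be close to $f$. We call $f$ **2-full** if its first and second derivatives span $\mathbb R^N$ at every point.

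### Rigidity

The isometric immersion system is overdetermined exactly when $N<s_n$, that is, when the codimension $p=N-n$ is less than $n(n-1)/2$. The basic uniqueness question is whether a generic submanifold is rigid throughout this range.

The Beez–Killing theorem settles $p=1$. Allendoerfer's theorem [1] covers $p\le n/3$, and do Carmo and Dajczer [3] gave a criterion for $p\le5$. The strongest generic result I know is that of Berger, Bryant and Griffiths [2]. For a general second fundamental form, they proved uniqueness when $p\le n$ and $n\ge 8$, with smaller bounds for smaller $n$. For $p\le (n-1)(n-2)/2$ they proved that the immersion depends on at most finitely many constants.

These uniqueness proofs recover the second fundamental form from the Gauss equation at a point. A dimension count shows that this is impossible for $M^3\subset\mathbb R^5$, and for large $n$ once $p>0.22\,n^2$. Our main theorem covers the whole overdetermined range.

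**Theorem A.** *Let $n\le N<s_n$.*

1. *There are an integer $r\ge3$ and a nonzero polynomial $P$ on the space of $r$-jets of maps $\mathbb R^n\to\mathbb R^N$ with the following property. Let $f$ be a 2-full $C^r$ immersion of a connected open set $U\subset \mathbb R^n$, with $P(j^rf)\ne0$ on a dense subset. Then every $C^r$ map $U\to\mathbb R^N$ inducing the same metric is congruent to $f$.*
2. *For every $n$-manifold $M$, the everywhere rigid immersions contain an open dense subset of the space of immersions $M\to\mathbb R^N$, in the Whitney $C^\infty$ topology.*

The bound is optimal. For $N\ge s_n$ and $n\ge2$, the Janet–Cartan theory gives nontrivial local isometric deformations of general analytic immersions (see [2]). Unlike the hypotheses in [1, 2, 3], our genericity condition involves higher derivatives and is not explicit.

### Products

The decomposition theorems of Moore [10], Nölker [12] and Tojeiro [14] describe immersions of product manifolds whose second fundamental form is *assumed* to be adapted to the product. Moore conjectured that for Riemannian products in the least codimension this assumption is unnecessary.

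**Moore's conjecture** ([10]; see [7, §3]). *If $M_a$, $a=1,2$, can be locally isometrically immersed in $\mathbb R^{N_a}$ but in no lower-dimensional Euclidean space, then every isometric immersion $M_1\times M_2\to\mathbb R^{N_1+N_2}$ is a product of immersions.*

Moore proved this for hypersurfaces [10]. He also proved it for factors of type number at least two [11], which forces each codimension to be at most half the dimension of the factor. Dajczer and Vlachos [5] proved splitting under bounds on the $s$-nullities, again in codimension less than half the dimension.

**Theorem B.** *Let $M_1,\dots,M_q$, $q\geq2$, be manifolds of dimensions $n_a\ge m$. Let $N_a\ge n_a$ satisfy $\sum N_a<s_m$. There are open dense sets $\mathcal G_a$ of immersions $M_a\to\mathbb R^{N_a}$ such that $f_1\times\dots\times f_q$ is 2-full and everywhere rigid whenever all $f_a\in\mathcal G_a$. In particular, $N_a$ is the least local immersion dimension for the induced metric on $M_a$, and Moore's conjecture holds for these metrics.*

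For two factors of dimension $n$, this allows every total codimension below $n(n-3)/2$.

**Theorem C.** *For every $n\ge35$ there is a smooth metric $g$ of positive curvature on $S^n$ such that:*

1. *no nonempty open subset of $(S^n,g)$ admits an isometric immersion into $\mathbb R^{4n}$;*
2. *the Riemannian product of $(S^n,g)$ with the unit sphere $S^3$ admits an isometric immersion into $\mathbb R^{4n+4}$.*

The two factors need at least $4n+1$ and $4$ dimensions. Hence the least immersion dimension, local or global, is not additive. Moreover, the image of any product of isometric immersions of these factors spans at least $4n+5$ dimensions. So the immersion in (2), followed by a linear inclusion, **disproves Moore's conjecture**, with compact simply connected factors.

### Method

If two immersions induce the same metric and the first is sufficiently transcendental, then every variation of the first is accompanied by a variation of the second. Moreover, every differential-algebraic relation between the two can be linearized. This idea is borrowed from the generic global rigidity of finite frameworks, due to Connelly [4] and Gortler, Healy and Thurston [6]. We implement it with Kähler differentials of differential fields, as in Johnson [8], and then compare principal symbols.

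## 2. Variations over a differential field

Let $K$ be a field of characteristic zero with commuting derivations $\partial_1,\dots,\partial_n$. Write $a_i$ for the $i$-th derivative of $a\in K$. A tuple in $K^N$ is **generic** if its entries and all their derivatives are algebraically independent over $\mathbb Q$.

Let $D=K[\partial_1,\dots,\partial_n]$ be the ring of formal differential operators, with $\partial_i\,a=a\,\partial_i+a_i$. It is a Noetherian domain. It therefore has an Ore division ring of fractions $\mathcal D$, which is flat over $D$. Order and principal symbol extend to $\mathcal D$ by
$$\operatorname{ord}(Q^{-1}R)=\operatorname{ord}R-\operatorname{ord}Q,\qquad \sigma(Q^{-1}R)=\sigma(R)/\sigma(Q)\in K(\xi),$$
where $\xi=(\xi_1,\dots,\xi_n)$ are indeterminates.

For an element of order at most $m$, let $\sigma_m$ be its principal symbol if the order is $m$, and zero otherwise. It is homogeneous of degree $m$. Taking common denominators shows that $\sigma_m$ is additive and that symbols multiply. The order of a tuple is the largest order of its entries.

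A **variation** is an additive map $\delta\colon K\to\mathcal D$ such that
$$\delta(ab)=a\,\delta b+b\,\delta a,\qquad \delta(a_i)=\partial_i\,\delta a,$$
with products taken in $\mathcal D$. Variations form a right $\mathcal D$-vector space. For $a\in K^N$, let $\tau(a)$ be the dimension of the right subspace of $\mathcal D^N$ formed by all the $\delta a$.

**Lemma 1.** *A tuple $a\in K^N$ is generic if and only if $\tau(a)=N$. If every variation that kills $a$ also kills a tuple $b$, then $\tau(a)\ge\tau(b)$.*

*Proof.* The space $\Omega=\Omega_{K/\mathbb Q}$ of Kähler differentials is a left $D$-module, with $\partial_i(u\,dv)=u_i\,dv+u\,dv_i$. Variations are the $D$-linear maps $\Omega\to\mathcal D$, that is, the linear functionals on the $\mathcal D$-vector space $\mathcal D\otimes_D\Omega$.

In characteristic zero, elements are algebraically independent exactly when their differentials are $K$-linearly independent. So $a$ is generic exactly when the differentials of its entries are $D$-independent. Equivalently, they are independent in $\mathcal D\otimes_D\Omega$, which means that a functional can take arbitrary values on them.

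The second assertion compares the kernels of the linear maps $\delta\mapsto\delta a$ and $\delta\mapsto\delta b$. ∎

Local submanifold geometry makes sense over $K$. Put $T=K^n$ and $V=T^*$, with basis $dx^1,\dots,dx^n$. Write $\eta\cdot\theta\in S^2V$ for the symmetric product. Give $K^N$ the standard bilinear form, and call $f\in K^N$ an *immersion* if $g_{ij}=\langle f_i,f_j\rangle$ is nondegenerate. Then $K^N=f_*T\oplus\mathcal N$, where $\mathcal N$ is the normal space. The usual formulas define the Levi-Civita connection and the second fundamental form $\alpha=\nabla^2f$. Put
$$A_\nu=\langle\alpha,\nu\rangle,\qquad E=\{A_\nu:\nu\in\mathcal N\}\subset S^2V.$$

For a $K$-vector space $L$, write $L_{\mathcal D}=L\otimes_K\mathcal D$ and $L(\xi)=L\otimes_KK(\xi)$. On tensors with entries in $\mathcal D$, both coefficients from $K$ and derivatives act by multiplication on the left. Symbols of elements of $E_{\mathcal D}$ lie in $E(\xi)$, since $E$ is defined by linear equations over $K$.

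Given a variation, put $\omega_i=\langle f_i,\delta f\rangle$ and let $w\in\mathcal N_{\mathcal D}$ be the normal part of $\delta f$. With $\nabla^s$ the symmetrized covariant derivative, the Leibniz rule gives
$$\tfrac12\delta g=\nabla^s\omega-A_w. \tag{1}$$
For $\mu\in\mathcal N$, vary $A_\mu=\langle\mu,f_{ij}-\Gamma_{ij}^kf_k\rangle$. The term containing $\delta\Gamma$ vanishes because $\mu$ is normal, and the term containing $\delta\mu$ lies in $E_{\mathcal D}$. Thus
$$\delta A_\mu\equiv\langle\mu,\nabla^2\delta f\rangle\pmod{E_{\mathcal D}}. \tag{2}$$

Call a subspace $L\subset S^2V$ **noncharacteristic** if $L(\xi)\cap\xi\cdot V(\xi)=0$.

**Lemma 2.** *If $L$ is noncharacteristic, $\omega\in V_{\mathcal D}$ and $\nabla^s\omega\in L_{\mathcal D}$, then $\omega=0$.*

*Proof.* Otherwise $\xi\cdot\sigma(\omega)$ is a nonzero element of $L(\xi)$. ∎

## 3. Proof of Theorem A

Throughout this section $n\le N<s_n$ and $p=N-n$. Thus $n\geq2$ and $p\le\binom n2-1$.

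**Lemma 3.** *A generic $f\in K^N$ is an immersion, the map $\nu\mapsto A_\nu$ is injective, and $E+KB$ is noncharacteristic for every $B\in S^2V$.*

*Proof.* The determinant of $g$ is a nonzero polynomial in the first derivatives, so $f$ is an immersion. For $A_1,\dots,A_p\in S^2V$, consider the $K$-linear map
$$B\longmapsto B\wedge A_1\wedge\dots\wedge A_p\wedge(\xi\cdot dx^1)\wedge\dots\wedge(\xi\cdot dx^n) \tag{3}$$
from $S^2V$ to $\Lambda^{N+1}(S^2V)\otimes K[\xi]$. Suppose its rank is at least $s_n-p$. Then the $A_a$ are independent, their span $L$ is noncharacteristic, and the kernel of (3) is exactly $L$. So $L+KB$ is noncharacteristic for every $B$. This rank condition is Zariski open and defined over $\mathbb Q$.

To see that it can hold, choose independent rational matrices $A_1,\dots,A_p$ in the space
$$\Big\{A: A_{ii}=0\text{ for all }i,\quad \sum_{i<j}A_{ij}=0\Big\},$$
which has dimension $\binom n2-1$. Suppose that $B=A+\xi\cdot\theta$, with $B\in S^2V$, $A\in L(\xi)$ and $\theta\in V(\xi)$. The diagonal entries give $\theta_j=B_{jj}/\xi_j$. Summing the entries above the diagonal gives
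$$\sum_{i<j}B_{ij}=\frac12\sum_{i\ne j}B_{jj}\frac{\xi_i}{\xi_j}.$$
Hence all $B_{jj}=0$, so $\theta=0$ and $B\in L$. The case $B=0$ shows that $L$ is noncharacteristic. The general case then shows that (3) has kernel $L$.

Now let $A_a\in E$ be the $(n+a)$-th component of $\alpha$. Its entries are rational functions over $\mathbb Q$ of the 2-jet of $f$. They take the values just chosen at the 2-jet of a suitable quadratic graph. The rank condition therefore holds for generic $f$. Since $\dim\mathcal N=p$, the lemma follows. ∎

For two maps $f,\tilde f$, put
$$\Delta_{ijkl}=\langle f_{ij},f_{kl}\rangle-\langle\tilde f_{ij},\tilde f_{kl}\rangle.$$
Objects attached to $\tilde f$ carry a tilde.

**Proposition 4.** *If $f\in K^N$ is generic and $\tilde f\in K^N$ satisfies $\tilde g=g$, then all $\Delta_{ijkl}=0$.*

*Proof.* **Step 1: $\tilde f$ is generic.** If $\delta\tilde f=0$, then $\delta g=0$. By (1) and Lemmas 2 and 3, we get $\omega=0$ and then $w=0$, so $\delta f=0$. Lemma 1 shows that $\tilde f$ is generic. Thus Lemma 3 applies to $\tilde f$ too.

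**Step 2: $E=\tilde E$.** Given $\nu\in\mathcal N$, Lemma 1 provides a variation with $\delta f=\nu$, regarded as a tuple of operators of order zero. Applying (1) to both immersions gives
$$\nabla^s\tilde\omega=\tilde A_{\tilde w}-A_\nu\in(\tilde E+KA_\nu)_{\mathcal D}.$$
By Lemmas 2 and 3, $\tilde\omega=0$. So $A_\nu=\tilde A_{\tilde w}$, and hence $A_\nu\in\tilde E$. As both spaces have dimension $p$, we get $E=\tilde E$.

Let $\Phi\colon\mathcal N\to\tilde{\mathcal N}$ be the isomorphism defined by $\tilde A_{\Phi\nu}=A_\nu$. We have also shown that
$$\delta f=\nu\quad\Longrightarrow\quad\delta\tilde f=\Phi\nu.$$

**Step 3: $\Phi$ is an isometry.** Apply this variation to the identity $A_\mu=\tilde A_{\Phi\mu}$, where $\mu\in\mathcal N$. By (2),
$$\langle\mu,\nabla^2\delta f\rangle-\langle\Phi\mu,\nabla^2\delta\tilde f\rangle\in E_{\mathcal D}.$$
Taking $\sigma_2$ gives
$$\big(\langle\mu,\nu\rangle-\langle\Phi\mu,\Phi\nu\rangle\big)\,\xi\cdot\xi\in E(\xi).$$
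Since $E$ is noncharacteristic, the coefficient vanishes. Thus $\Phi$ is an isometry and $\tilde\alpha=\Phi\alpha$. The two immersions have the same Christoffel symbols, so $\Delta_{ijkl}=0$. ∎

We now turn this into a statement about finitely many derivatives of real maps.

**Proposition 5.** *There are $r\ge3$ and a nonzero polynomial $P$ on $r$-jets, with rational coefficients, such that any two $C^r$ maps $f,\tilde f\colon U\subset\mathbb R^n\to\mathbb R^N$ with $g=\tilde g$ satisfy $P(j^rf)\,\Delta_{ijkl}=0$ for all indices.*

*Proof.* Let $R=\mathbb Q\{f,\tilde f\}$ be the ring of differential polynomials in $2N$ indeterminates. Let $I$ be the differential ideal generated by the $g_{ij}-\tilde g_{ij}$. Fix one $\Delta=\Delta_{ijkl}$, and consider the multiplicative set
$$S=\{P\Delta^\ell: 0\ne P\in\mathbb Q\{f\},\ \ell\ge0\}.$$

Suppose $I\cap S=\emptyset$. Then some prime $\mathfrak p$, minimal over $I$, is disjoint from $S$. In a $\mathbb Q$-algebra, primes minimal over a differential ideal are differential (see [9]). So the fraction field of $R/\mathfrak p$ is a differential field. In it $f$ is generic, $g=\tilde g$ and $\Delta\ne0$. This contradicts Proposition 4.

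Thus some $P\Delta^\ell$ is a finite $R$-linear combination of derivatives of the $g_{ij}-\tilde g_{ij}$. Take the product of these finitely many polynomials $P$, and take $r\geq 3$ at least as large as all the orders that occur. ∎

The next lemma is classical; compare [13].

**Lemma 6.** *Let $f,\tilde f\colon U\to\mathbb R^N$ be $C^3$ immersions of a connected manifold of any dimension. Suppose that $g=\tilde g$, that all $\Delta_{ijkl}=0$, and that $f$ is 2-full. Then $f$ and $\tilde f$ are congruent.*

*Proof.* The products $\langle f_{ij},f_k\rangle$ are determined by $g$. So the first and second derivatives of the two maps have the same Gram matrix. There is therefore a unique $C^1$ map $O\colon U\to O(N)$, independent of coordinates, with $Of_i=\tilde f_i$ and $Of_{ij}=\tilde f_{ij}$.

The matrices $S_k=O^{-1}\partial_kO$ are skew. Differentiation shows that $S_kf_i=0$ and that $S_kf_{ij}$ is symmetric in $i,j,k$. Hence
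$$\langle S_kf_{ij},f_{lm}\rangle=-\langle f_{ij},S_kf_{lm}\rangle$$
is symmetric in $i,j,k$ and in $k,l,m$, and so in all five indices. It also changes sign when $(i,j)$ and $(l,m)$ are exchanged, so it vanishes. By 2-fullness, $S_k=0$. Thus $O$ is constant, and so is $\tilde f-Of$. ∎

Proposition 5 and Lemma 6 prove part (1) of Theorem A. Part (2) follows from them and the next lemma, applied with $Q=P$.

**Lemma 7.** *Fix a nonzero polynomial $Q$ on $r$-jets, and a locally finite family of compact coordinate balls whose interiors cover $M^n$. There is an open dense set of immersions $f\colon M\to\mathbb R^N$ that are 2-full and satisfy $Q(j^rf)\neq0$ on a dense subset of each ball.*

*Proof.* For $p>0$, failure of 2-fullness is a closed condition on jets of immersions, of codimension $s_n-p+1>n$. By Thom's jet transversality theorem, it is avoided by an open dense set of immersions. For $p=0$, every immersion is 2-full.

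On each compact ball, require also that $j^rf$ be transverse to a Whitney stratification of the closed algebraic set $\{Q=0\}$. This condition is open and dense, and it makes the zero set of $Q(j^rf)$ nowhere dense. The intersection of these conditions is open by local finiteness and dense by the Baire property. ∎

## 4. Proof of Theorem B

Put $N=\sum N_a$. Since $2m\le N<s_m$, we have $m\ge4$. Let $P$ and $r$ be given by Proposition 5 for maps $\mathbb R^m\to\mathbb R^N$.

Work in product coordinates $x=(x^1,\dots,x^q)$, with $x^a\in\mathbb R^{n_a}$, and put $f=f_1\times\dots\times f_q$. Let $\iota\colon\mathbb R^m\to\prod\mathbb R^{n_a}$ be the diagonal inclusion into the first $m$ coordinates of each factor. Put $\phi_x(t)=x+\iota t$. Expanding $P$ in monomials gives
$$P\big(j^r_0(f\circ\phi_x)\big)=\sum_{j_1,\dots,j_q} c_{j_1\dots j_q}\prod_a Q_{a,j_a}(j^rf_a)(x^a). \tag{4}$$
The coefficients are not all zero, and for each $a$ the $Q_{a,j}$ are distinct monomials.

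In the field of rational functions over $\mathbb Q$ in all the jet variables, the constants of $\partial_1$ are just $\mathbb Q$. So, for each $a$, the Wronskian of the $Q_{a,j}$ with respect to $\partial_1$ is a nonzero differential polynomial. Let $\mathcal G_a$ be the set that Lemma 7 gives for this Wronskian.

If $f_a\in\mathcal G_a$, the functions $Q_{a,j}(j^rf_a)$ are linearly independent over $\mathbb R$ on every nonempty open subset of each coordinate ball. Hence (4) does not vanish identically on any open box. It is therefore nonzero for a dense set of $x$.

Let $F$ be a map of an open subset of the product into $\mathbb R^N$, inducing the same metric as $f$. Fix a point $x$ of its domain at which (4) is nonzero. Consider polynomial maps $\phi$ on $\mathbb R^m$ of degree at most $r$, with $\phi(0)=x$. The number $P(j_0^r(f\circ\phi))$ is a nonzero polynomial in the coefficients of $\phi$.

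The maps $f\circ\phi$ and $F\circ\phi$ induce the same metric. By Proposition 5, their $\Delta_{1234}$ vanishes at $0$ for a dense set of $\phi$, and hence for all $\phi$. Taking $\phi$ linear shows that every $\Delta_{ijkl}$ of the pair $(f,F)$ vanishes at $x$. By density, they vanish everywhere. A product of 2-full immersions is 2-full, so Lemma 6 shows that $f$ is everywhere rigid.

If an open subset of some $M_a$ could be isometrically immersed in $\mathbb R^{N_a-1}$, an open subset of the product could be isometrically immersed in a hyperplane of $\mathbb R^N$. This contradicts rigidity and 2-fullness. ∎

## 5. Proof of Theorem C

Let $\mathbb H$ denote the quaternions. Let $J_1,J_2,J_3$ be left multiplication by $\mathbf i,\mathbf j,\mathbf k$ on $\mathbb H^{n+1}=\mathbb R^{4n+4}$. In this section $a,b\in\{1,2,3\}$. Call an immersion $f\colon S^n\to\mathbb H^{n+1}$ **horizontal** if
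$$\langle f,f\rangle=1,\qquad\langle J_af,df\rangle=0\quad(a=1,2,3). \tag{5}$$

Let $g$ be the metric induced by such an $f$. For a unit quaternion $q$, put $F(x,q)=qf(x)$. Then $dF=q\,(df+q^{-1}dq\,f)$, and $q^{-1}dq$ is imaginary. By (5),
$$|dF|^2=g+|dq|^2.$$
So part (2) of Theorem C holds for every horizontal $f$. We construct one for which part (1) holds.

### 5.1. Horizontal spheres depending on three functions

Let $x\in S^n\subset\mathbb R^{n+1}$ be the position vector. We seek
$$f=z/|z|,\qquad z=x+\mathbf iy_1+\mathbf jy_2+\mathbf ky_3,\qquad y_a\colon S^n\to\mathbb R^{n+1}.$$
Giving $y_a$ is equivalent to giving the function $\lambda_a=\langle y_a,x\rangle$ and the 1-form $\beta_a=\langle y_a,dx\rangle$. Condition (5) becomes
$$d\lambda_a-2\beta_a+\kappa_a=0,\qquad \kappa_1=\langle y_2,dy_3\rangle-\langle y_3,dy_2\rangle,$$
with $\kappa_2,\kappa_3$ defined cyclically.

Let $G$ be the Green operator of the round Hodge Laplacian. There are no nonzero harmonic 1-forms, so $\kappa_a=dGd^*\kappa_a+d^*Gd\kappa_a$. It therefore suffices to choose functions $h_1,h_2,h_3$ and solve
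$$\lambda_a=2h_a-Gd^*\kappa_a,\qquad\beta_a=dh_a+\tfrac12d^*Gd\kappa_a. \tag{6}$$

Both $\kappa_a$ and $d\kappa_a$ involve at most first derivatives of $y$. By the Schauder estimates, (6) has the form $y=Lh+\mathcal B(y,y)$. Here $L\colon C^{3,1/2}\to C^{2,1/2}$ is bounded linear, and $\mathcal B$ is bounded bilinear on $C^{2,1/2}$. The implicit function theorem gives a unique small solution for small $h$, depending smoothly on $h$.

By uniqueness, the solution map commutes with $SO(n+1)$. If $h$ is smooth, its orbit map under this group is smooth. Then so is the orbit map of $y$, and hence $y$ is smooth.

The resulting $f$ is a horizontal immersion, $C^2$-close to the round sphere. By the Gauss equation it has positive curvature. Note that
$$\rho_a:=d^*\beta_a=d^*dh_a.$$

Fix standard stereographic coordinates $t$. Choose a countable dense set $\Sigma$ of points $t_0$, each with algebraically independent coordinates over $\mathbb Q$. The linear map sending $h$ to a finite jet of $\rho=(\rho_1,\rho_2,\rho_3)$ at a point is onto. By Baire's theorem, we can choose a small smooth $h$ such that, at every $t_0\in\Sigma$, the Taylor coefficients of $\rho$ are algebraically independent over $\mathbb Q(t_0)$. This fixes $f$ and $g$.

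Suppose, for a contradiction, that $\tilde f$ is an isometric immersion of a nonempty open subset of $(S^n,g)$ into $\mathbb R^{4n}$.

### 5.2. The variations of $f$

Take Taylor series at a point $t_0\in\Sigma$ in the domain of $\tilde f$. Make a formal change of coordinates $t=t_0+\psi(v)$, with $\psi(0)=0$, whose coefficients are algebraically independent over the field generated by $t_0$ and the Taylor coefficients of $\rho$.

Let $K$ be the algebraic closure of the fraction field of $\mathbb R[[v_1,\dots,v_n]]$, with the derivations $\partial/\partial v_i$. We now regard $f$ and $\tilde f$ as immersions over $K$, and use the notation of §2.

The tuple $(t,\rho)\in K^{n+3}$ is generic. Indeed, its Taylor coefficients in $v$ up to any given order generate the same field as $t_0$ and the coefficients of $\psi$ and of $\rho(t)$ up to that order. The two lists have the same length. So the first list is algebraically independent, which excludes any differential relation.

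The entries of $(t,\rho)$ are algebraic over the differential field generated by $f$. This is because $z=f/|\operatorname{Re}f|$, while $t$ and $\rho_a=d^*\beta_a$ are rational in $z$ and its derivatives. Thus $\delta f=0$ implies $\delta(t,\rho)=0$. Lemma 1 gives
$$\tau(f)\ge n+3. \tag{7}$$

Taking the exterior derivative in (5) gives $\langle J_af_i,f_j\rangle=0$. Hence there is an orthogonal decomposition
$$K^{4n+4}=f_*T\oplus Kf\oplus\bigoplus_aKJ_af\oplus W,\qquad W=\bigoplus_aJ_af_*T.$$
With respect to it, $\alpha=-g\,f+\alpha^W$, where $\alpha^W$ takes values in $W$. For $\eta\in V$, put
$$\nu_a(\eta)=J_af_*\eta^\sharp,\qquad C_a(\eta)=A_{\nu_a(\eta)}.$$

Given a variation, define $u_a\in\mathcal D$ by $2u_a=\langle J_af,\delta f\rangle$. Varying (5) gives $\langle f,\delta f\rangle=0$ and
$$0=\partial_i\langle J_af,\delta f\rangle-2\langle J_af_i,\delta f\rangle.$$
Thus $\langle J_af_i,\delta f\rangle=\partial_iu_a$, and $\delta f$ is determined by $(\omega,u_1,u_2,u_3)\in\mathcal D^{n+3}$. By (7), all values of this tuple occur. In particular, there are variations $\delta_1,\delta_2,\delta_3$ with
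$$\delta_bf=2J_bf+\nu_b(\partial),\qquad\tfrac12\delta_bg=-C_b(\partial), \tag{8}$$
where $\partial=(\partial_1,\dots,\partial_n)\in V_{\mathcal D}$.

**Lemma 8.** *If $\sum_aC_a(\eta_a)$ restricts to zero on a subspace of $T$ of codimension at most $9$, then all $\eta_a=0$.*

*Proof.* The tensors $c^a_{ijk}=\langle f_{ij},J_af_k\rangle$ are symmetric, as one sees by differentiating $\langle f_j,J_af_k\rangle=0$. Also $C_a(\eta)=c^a(\eta^\sharp,\cdot,\cdot)$. By (8), $\delta_bc^a_{ijk}$ has order at most $3$, and
$$\sigma_3(\delta_bc^a_{ijk})=\mathbf 1_{a=b}\,\xi_i\xi_j\xi_k. \tag{9}$$
So the Kähler differentials of the $c^a_{ijk}$, $i\le j\le k$, are linearly independent. These elements are therefore algebraically independent over $\mathbb Q$.

Fix a nonzero triple $(X_a)\in T^3$ and a subspace $U$ of codimension $9$. The equation $\sum_ac^a(X_a,\cdot,\cdot)|_U=0$ imposes $s_{n-9}$ independent linear conditions on a triple of cubic forms. Letting $[X_1:X_2:X_3]$ and $U$ vary, the exceptional triples of cubic forms make up a closed set defined over $\mathbb Q$, of codimension at least
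$$s_{n-9}-(3n-1)-9(n-9).$$
This is positive for $n\ge35$. So $(c^1,c^2,c^3)$ is not exceptional. ∎

### 5.3. The contradiction

The normal space $\tilde{\mathcal N}$ has dimension $3n$, so $\dim\tilde E\le3n$. This time $\tilde f$ need not be generic, and we first have to deal with the possibility that $\tilde E$ is characteristic.

**Step 1: choice of a subspace.** For a subspace $U\subset T$, let $E_U\subset S^2U^*$ be spanned by the restrictions of $\tilde E$ and of all $\nabla^s\theta$ with $\theta\in V$ and $\theta|_U=0$. On such $\theta$, the map $\theta\mapsto(\nabla^s\theta)|_U$ is $K$-linear.

Call $U$ *good* if the cone of forms of rank at most $2$ in $E_U$ has dimension at most $\dim U-2$.

Suppose $U$ is not good. Take a general point $A$ of a component of this cone of dimension at least $\dim U-1$. The rank is locally constant on the component near $A$. So every tangent vector to the component at $A$ is an element of $E_U$ that restricts to zero on $\ker A$. Choose $U'\subset\ker A$ of codimension $2$ in $U$. Then
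$$\dim E_{U'}\le\dim E_U-(\dim U-1)+2.$$

Start from $U=T$ and repeat. Four such steps would lower $\dim E_U$ by at least $4n-24>3n$, which is impossible. We therefore reach a good $U$ of codimension at most $6$, and
$$U=T\quad\text{or}\quad\dim E_U<3n. \tag{10}$$

A nonzero quadratic form has at most two linear factors, up to scale. Since $U$ is good, it follows that
$$U^*\longrightarrow S^2U^*/E_U,\qquad\theta\longmapsto\zeta|_U\cdot\theta, \tag{11}$$
is injective for all $\zeta\in V$ outside a closed set of codimension at least $2$. In particular, it is injective over $K(\xi)$ for $\zeta=\xi$.

**Step 2: determination of $\tilde E$.** For the variation $\delta_b$, equations (1) and (8) give
$$\nabla^s\tilde\omega+C_b(\partial)=\tilde A_{\tilde w}. \tag{12}$$
Choose a complement $V'$ to the annihilator of $U$ in $V$. Let $\omega'$ be the component of $\tilde\omega$ in $V'_{\mathcal D}$. If $\theta|_U=0$ and $u\in\mathcal D$, then $\nabla^s(\theta u)|_U=(\nabla^s\theta)|_U\,u$. Hence
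$$\big(\nabla^s\omega'+C_b(\partial)\big)\big|_U\in(E_U)_{\mathcal D}.$$

If $\omega'$ had positive order, the leading symbol would contradict the injectivity of (11). So $\theta_b:=\sigma_0(\omega')\in V'(\xi)$ is defined, and
$$\big(\xi\cdot\theta_b+C_b(\xi)\big)\big|_U\in E_U(\xi).$$
By (11) and Cramer's rule, the rational function $\theta_b$ is regular outside a set of codimension at least $2$. It is therefore a polynomial. Being homogeneous of degree zero, it lies in $V'$. Thus, for every $\eta\in V$, the form
$$B_b(\eta):=C_b(\eta)+\eta\cdot\theta_b$$
restricts to an element of $E_U$.

Put $U_0=\bigcap_a\ker\theta_a$. If $\sum_aB_a(\eta_a)|_U=0$, then $\sum_aC_a(\eta_a)$ vanishes on $U\cap U_0$, which has codimension at most $9$. By Lemma 8, all $\eta_a=0$. Hence $\dim E_U\ge3n$, and (10) forces $U=T$.

So $T$ is good, $\tilde E$ is noncharacteristic of dimension $3n$, and $\mu\mapsto\tilde A_\mu$ is injective. Define $\tilde\nu_a(\eta)\in\tilde{\mathcal N}$ by
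$$\tilde A_{\tilde\nu_a(\eta)}=C_a(\eta)+\eta\cdot\theta_a. \tag{13}$$
Then $\Phi\colon\nu_a(\eta)\mapsto\tilde\nu_a(\eta)$ is an isomorphism $W\to\tilde{\mathcal N}$. Since $\tilde\omega$ has order at most $0$, equation (12) shows that $\delta_b\tilde f$ has order $1$ and symbol $\tilde\nu_b(\xi)$.

**Step 3: $\Phi$ is an isometry.** Fix $a$ and $b$. Apply $\delta_b$ to (13), with $\eta$ running through the coordinate basis of $V$. Using (2), (9) and $\operatorname{ord}\delta_bg\le1$, we obtain
$$\eta\cdot\delta_b\theta_a\equiv\Lambda(\eta)\pmod{\tilde E_{\mathcal D}},$$
where $\Lambda(\eta)$ has order at most $3$ and
$$\sigma_3\Lambda(\eta)=\ell(\eta)\,\xi\cdot\xi,\qquad
\ell(\eta)=\langle\tilde\nu_a(\eta),\tilde\nu_b(\xi)\rangle-\langle\nu_a(\eta),\nu_b(\xi)\rangle.$$
The resulting relations between symbols extend linearly to all $\eta\in V(\xi)$.

Suppose that $\delta_b\theta_a$ has order at least $3$, with principal symbol $\vartheta\ne0$. Then $\eta\cdot\vartheta\in\tilde E(\xi)$ for every $\eta\in\ker\ell$. This gives a linear space of dimension at least $n-1$ consisting of forms of rank at most $2$. The dimension of a variety is unchanged by field extension, so this contradicts the goodness of $T$.

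Hence $\delta_b\theta_a$ has order less than $3$, and $\ell(\eta)\,\xi\cdot\xi\in\tilde E(\xi)$. Since $\tilde E$ is noncharacteristic, $\ell=0$. Thus $\Phi$ is an isometry.

**Step 4: the Gauss equation.** By (13) and Step 3, $\tilde\alpha=\Phi\alpha^W$ on $U_0$. On the other hand, $\alpha=\alpha^W-g\,f$, where $f$ is a unit vector orthogonal to $W$. The two immersions have the same curvature tensor. Subtracting their Gauss equations gives
$$g(X,X')\,g(Y,Y')-g(X,Y')\,g(Y,X')=0\qquad\text{for all }X,X',Y,Y'\in U_0.$$
Thus $g|_{U_0}$ has rank at most $1$. But $g$ is nondegenerate and $U_0$ has codimension at most $3$, so this rank is at least $n-6$. This contradiction proves Theorem C. ∎
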